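\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ball}{Ball}

\title[Spectral CLT for nodal components]{A spectral central limit theorem for the number of nodal components of Gaussian fields on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a smooth, locally non-degenerate Gaussian field on a closed manifold of bounded geometry and large volume $n$, and let $Y$ be the number of connected components of its zero set. The known central limit theorems for this non-local quantity require a stationary field with rapidly decaying correlations.

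We prove a central limit theorem for $Y$, with a polynomial rate, under one global assumption: the largest eigenvalue of the covariance operator is at most $n^{1/400}$. No symmetry and no decay of correlations are assumed.

As a consequence, the number of nodal domains of Riemannian random waves is asymptotically Gaussian on every closed manifold of dimension $d\ge2$. This covers all band-limited ensembles and the monochromatic ensembles with spectral window of width $\lambda^{1-d/400}$ or more. In high dimension it covers windows of bounded width.

The proof combines the Malliavin--Stein method with a quantitative Sard theorem and an argument from percolation theory.

\medskip\noindent
{\it Keywords:} Spectral central limit theorem, nodal domains, Riemannian random waves, long memory, Malliavin--Stein method.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, whose volume $n=\Vol(M)$ is our large parameter. Let $B=(B_x)_{x\in M}$ be a real centered Gaussian field with smooth paths and covariance $C(x,y)=\E[B_xB_y]$. Its Cameron--Martin space is denoted by $\HH$, with norm $|\cdot|$. The connected components of the zero set of a function are its {\bf nodal components}.

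We also fix a function $\varphi$, with values in $[-1,1]$, on the set of diffeomorphism types of closed connected $(d-1)$-manifolds. If $0$ is a regular value of $u:M\to\R$, we put
\begin{equation}\label{defY}
Y(u)=\sum_{\Gamma}\varphi(\Gamma),
\end{equation}
where $\Gamma$ runs over the nodal components of $u$. We write $Y_D(u)$ for the sum over the components contained in a set $D$. This paper is about the fluctuations of $Y=Y(B)$. The basic case is $\varphi=1$, where $Y$ is the {\bf nodal count}.

\subsection{Previous results}
For \emph{local} functionals such as $\int\psi(B_x)dx$, the theorem of Breuer and Major \cite{BM} gives Gaussian fluctuations when a suitable power of the covariance is integrable. Maini and Nourdin \cite{MN} discovered that, for isotropic fields, integrability can be traded for a condition on the spectral measure. They obtained in this way central limit theorems for long-memory fields, Berry's random wave \cite{Berry} among them. See \cite{Gass,Grotto} for later progress, and \cite{ST} for the nodal volume on general manifolds.

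The nodal count is not local, since a small change of $B$ near one point may join two components of any size. Its law of large numbers is due to Nazarov and Sodin \cite{NS09,NS16}, and was refined according to topological type by Sarnak and Wigman \cite{SW}. These results hold on every closed manifold.

Much less is known about fluctuations. For planar random waves, Bogomolny and Schmit \cite{BS} predicted Gaussian fluctuations from a percolation model. On the two-sphere, Nazarov and Sodin \cite{NS20} bounded the variance from below by a small power of the volume. Beliaev, McAuley and Muirhead \cite{BMM1} proved a central limit theorem for a class of stationary fields on $\R^d$ whose correlations decay faster than $|x|^{-9d}$. They also found a covariance formula, which yields upper bounds on the variance for more general stationary fields \cite{BMM2}. Functional and quantitative versions of the central limit theorem, again for weakly dependent stationary fields, are in \cite{HL,McA}. The lattice Gaussian free field is treated in \cite{MM}. We know of no limit law in the literature for the nodal count of random waves on a general manifold.

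\subsection{Motivating example}
Let $(X,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$, and let $(e_j)$ be a real orthonormal basis of $L^2(X)$ with $-\Delta e_j=\lambda_j^2e_j$. The {\bf Riemannian random wave} \cite{Zelditch,SW} with frequency $\lambda$ and window width $w$ is
\[
f_{\lambda,w}=\sum_{\lambda-w<\lambda_j\le\lambda}N_je_j,\qquad N_j\ \text{independent }N(0,1).
\]
It is {\bf band-limited} if $w$ is proportional to $\lambda$, and {\bf monochromatic} if $w=o(\lambda)$. When $w\to\infty$ and $w=o(\lambda)$, its local limit is Berry's random wave. The correlations are slowly decaying and oscillating in both regimes, and in general the field has no symmetry.

Below, $d_W$ is the Wasserstein distance and $N\sim N(0,1)$.

\begin{theorem}\label{thm:waves}
Let $Y$ be the number of nodal components, or the number of nodal domains, of $f_{\lambda,w}$. There are constants $w_0$ and $K$, depending only on $(X,g)$, such that
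\[
d_W\left(\frac{Y-\E Y}{\sqrt{\Var Y}},N\right)\le K\lambda^{-d/600}
\]
whenever
\[
w_0\max\big(1,\lambda^{1-d/400}\big)\le w\le\lambda .
\]
In this range, $\lambda^{d-o(1)}(w/\lambda)^6\le\Var Y\le\lambda^{d+1+o(1)}/w$.

If $w\ge\beta\lambda$ for a fixed $\beta>0$, the same conclusions hold for the sum \eqref{defY}, provided that $\varphi(\Gamma)\ne0$ for some closed connected hypersurface $\Gamma\subset\R^d$. The constants then also depend on $\beta$ and $\varphi$.
\end{theorem}

Nothing is assumed about the geodesic flow. For $d\ge400$, all windows of width at least $w_0$ are allowed.

\subsection{Main result}
Theorem \ref{thm:waves} is a special case of a general criterion. We first list its local assumptions, which involve constants $a\in(0,1)$ and $A,A_0,A_1,\ldots\ge1$.

\begin{itemize}
\item[(H1)] {\bf Smoothness.} The injectivity radius of $M$ is at least $a$. For every $k$, the $k$th covariant derivative of the curvature is bounded by $A_k$, and $\E|\nabla^kB_x|^2\le A_k$ for all $x$.
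\item[(H2)] {\bf Non-degeneracy.} For all $x,y$, the covariance matrix of $(B_x,\nabla B_x)$ is at least $a\,\mathrm{Id}$, and
\[
\Var(B_y\mid B_x,\nabla B_x)\ge a\min(1,\dist(x,y))^4 .
\]
\item[(H3)] {\bf A local transition is possible.} For every $x\in M$ there are an open set $D$, a point $z$ with $\ball(z,a)\subset D\subset\ball(x,A)$, and $u\in\HH$ of norm at most $A$, with the following properties. We have $u(z)=0$ and $\nabla u(z)=0$,
\[
|u(y)|\ge a\ \text{ on }\partial D,\qquad |u(y)|+|\nabla u(y)|\ge a\dist(y,z)\ \text{ on }D,
\]
and $|Y_D(u+s)-Y_D(u-s)|\ge a$ for all small $s>0$.
\end{itemize}

Assumption (H3) serves only to bound the variance from below. The strength of the memory is measured by
\[
\Lambda=\max\big(1,\ \text{largest eigenvalue of the operator with kernel $C$ on }L^2(M)\big).
\]
Thus $\norm h_{L^2(M)}^2\le\Lambda|h|^2$ for $h\in\HH$.

\begin{theorem}[Spectral CLT for nodal components]\label{thm:main}
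Assume \textup{(H1)--(H3)} and the spectral condition
\begin{equation}\label{spectral}
\Lambda\le n^{1/400}.
\end{equation}
Let $\gamma>0$. If $n$ exceeds a threshold depending only on $\gamma$, $d$ and the constants in \textup{(H1)--(H3)}, then
\[
n^{1-\gamma}\Lambda^{-6}\le\Var Y\le n^{1+\gamma}\Lambda
\]
and
\[
d_W\left(\frac{Y-\E Y}{\sqrt{\Var Y}},N\right)\le n^{-1/600}.
\]
\end{theorem}

As in \cite{MN}, a spectral condition has the advantage of taking oscillations into account. Schur's test gives $\Lambda\le1+\sup_x\int|C(x,y)|dy$, but $\Lambda$ can be far smaller. For instance, it is bounded for band-limited waves, although their limiting covariance is not integrable. It also matters that the exponent in \eqref{spectral} does not depend on $d$, because a window of bounded width has $\Lambda$ of order $n^{1/d}$.

\subsection{Possible extensions}
We have not optimized the exponent $1/400$. By analogy with local functionals, one may hope for any exponent below $1/2$. Our result does not reach very narrow windows in low dimension, and so it says nothing about a single eigenspace of the two-sphere. It does not identify the leading term of the variance either.

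\subsection{Plan of the paper}
The field $B$ may be real analytic, in which case it cannot be resampled locally. We therefore add a small finite-range noise and average over it. The smoothed functional is introduced in Section \ref{sec:prelim}, along with other preliminaries.
\begin{enumerate}
\item In Section \ref{sec:hess} we bound its Hessian, which gives a normal approximation. Large components are controlled by a Gaussian version of the tilting argument of Aizenman, Kesten and Newman \cite{AKN,GGR}. Their argument was used for normal approximation, in another setting, by Chatterjee and Sen \cite{CS}.
\item In Section \ref{sec:remove}, the main step, we remove the noise. The points at which the topology can change are sparse, and on such a set an independent copy of $B$ behaves almost like independent noise. The distinction between stable and unstable places comes from \cite{NS09}. Resolving almost singular points by an independent copy is an idea from \cite{NS20}. Gaussian interpolation was applied to the nodal count in \cite{BMM2}.
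\item In Section \ref{sec:lower} we bound the variance from below and prove Theorem \ref{thm:main}.
\end{enumerate}
Theorem \ref{thm:waves} is deduced in Section \ref{sec:waves}.

\section{Preliminaries for the proof of Theorem \ref{thm:main}}\label{sec:prelim}

The assumptions of Theorem \ref{thm:main} are in force until the end of Section \ref{sec:lower}, and $n$ is large.

\subsection{Notation, cells and auxiliary noise}
Fix a small $\eps>0$ and set
\[
L=n^\eps,\qquad k=\lceil10^4d/\eps\rceil,\qquad \ell=k+d+1 .
\]
Constants $c>0$, and those implicit in $O(\cdot)$, depend only on $\eps$, $d$ and (H1)--(H3). We write $P\lesssim Q$ if $P=O(L^pQ)$ with $p$ depending \emph{only on $d$}. A function $u$ is {\bf tame} if $\norm u_{C^k}=O(L)$.

Fix a small constant $r\le a/100$ such that $C(x,y)\ge a/2$ when $\dist(x,y)\le10r$. Let $(x_i)_{i\in I}$ be a maximal $r$-separated set, so that $|I|$ is of order $n$. The {\bf cells} are the balls $Q_i=\ball(x_i,2r)$, and we put $Q_i^*=\ball(x_i,3r)$. Let $(\chi_i)$ be a partition of unity with uniformly bounded derivatives, with $\chi_i$ compactly supported in $Q_i$. We write $\norm v_i$ for the Sobolev norm of $H^\ell(Q_i^*)$ in normal coordinates. It controls the $C^k(Q_i^*)$ norm.

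By (H1), $\norm h_{H^m(M)}^2=O_m(n|h|^2)$ for all $m$ and $h\in\HH$. Interpolation between $L^2$ and $H^m$, with $m\ge\ell/\eps$, gives
\begin{equation}\label{bessel}
\sum_i\norm h_i^2\lesssim\Lambda|h|^2,\qquad h\in\HH .
\end{equation}
Put $C_y=C(y,\cdot)$ and $c_{ij}=\sup_{y\in Q_j}\norm{C_y}_i$. By the Sobolev embedding, $c_{ij}^2$ is at most a constant times
\[
\sum_{p,q\le\ell}\int_{Q_i^*\times Q_j^*}|\nabla_x^p\nabla_y^qC|^2 .
\]
For fixed $x$, the components of $\nabla_x^pC(x,\cdot)$ are bounded in $\HH$. So \eqref{bessel} and the symmetry of $C$ give
\begin{equation}\label{rows}
\sum_j(c_{ij}^2+c_{ji}^2)\lesssim\Lambda .
\end{equation}

Let $(\xi_i)_{i\in I}$ be independent centered Gaussian fields, independent of $B$, where $\xi_i$ has Cameron--Martin space $H^\ell(Q_i^*)$. Their paths are $C^k$ by the choice of $\ell$. The {\bf auxiliary noise} is $\xi=\sum_i\chi_i\xi_i$. By Gaussian concentration, $B$, $\xi$ and all the $\xi_i$ are tame outside an event of probability smaller than any power of $1/n$.

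\subsection{Almost singular zeros}
A singular zero of $u$ is a point where $u$ and $\nabla u$ both vanish. Along a path of functions without singular zeros, the zero set moves by an isotopy, so $Y$ is constant. Set $m(u)=\min_M(|u|+|\nabla u|)$ and
\[
\Sigma_t(u)=\{|u|+|\nabla u|\le L^2t\},\qquad U_t(u)=\{i:\ Q_i\cap\Sigma_t(u)\ne\emptyset\}.
\]

\begin{lemma}[Yomdin \cite{Y83,Y85}]\label{lem:yomdin}
\textup{(a)} Let $u$ be $C^k$ on a ball of radius $\rho$ in $\R^d$, with $\rho^k|\nabla^ku|\le R$. For $e>0$, the set of $t\in\R$ such that $|u+t|+\rho|\nabla u|\le e$ at some point of the ball has measure $O(e(1+R/e)^{d/k})$.

\textup{(b)} If $u\in C^k(M)$ and $m(u)>0$, then a ball of radius $2$ meets
\[
O\big((1+\norm u_{C^k}/m(u))^{d/k}\big)
\]
nodal components of $u$.
\end{lemma}

\begin{proof}
Part (a) is the scalar case of the quantitative Sard theorem of \cite{Y83}, which covers $u(\{\rho|\nabla u|\le e\})$ by $O((1+R/e)^{d/k})$ intervals of length $e$.

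For (b), let $m=m(u)$. Cover the ball by the stated number of coordinate cubes, on each of which $u$ is within $m/4$ of a polynomial $P$ of degree less than $k$. In such a cube, the set $\{|P|\le m/4\}$ has $O(1)$ components \cite{Milnor}. It contains the zeros of $u$ and lies in $\{|u|\le m/2\}$. The gradient flow identifies the last set with $\{u=0\}\times[-m/2,m/2]$, so each of its components contains just one nodal component.
\end{proof}

Let $X$ be $B$ or $\xi$, and let $i\in I$. We can write $X=X^\perp+Ng$, where $N\sim N(0,1)$ is independent of $X^\perp$, and $g$ is deterministic with $\norm g_{C^k}=O(1)$ and $g\ge c$ on $Q_i^*$. For $B$, take a multiple of $C_{x_i}$. For $\xi$, take a multiple of the sum of those $\chi_j$ whose support meets $Q_i^*$.

Let $u$ be tame, let $Q\subset Q_i^*$ be a ball of radius $\rho$, and let $e\ge n^{-2000}$. Lemma \ref{lem:yomdin}(a), applied to $u/g$, gives
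\begin{equation}\label{sard}
\mathrm{Leb}\Big\{t:\ \inf_Q\big(|u+tg|+\rho|\nabla(u+tg)|\big)\le e\Big\}\lesssim e .
\end{equation}
Conditioning on $X^\perp$, we deduce that for $n^{-10}\le t\le2$,
\begin{equation}\label{anti}
\Prob\Big(\inf_Q\big(|u+tX|+\rho|\nabla(u+tX)|\big)\le e\Big)\lesssim\frac et .
\end{equation}
In particular, $\Prob(i\in U_\delta(u+tX))\lesssim\delta/t$ for $\delta\ge n^{-10}$.

The same argument works for all $e>0$ and all $u\in C^k$ if we keep the factor $(1+R/e)^{d/k}$. Together with Lemma \ref{lem:yomdin}(b), it shows that $Y(u+tX)$ is almost surely well defined and that
\begin{equation}\label{moments}
\norm{Y(u+tX)}_{L^8}\lesssim n(1+\norm u_{C^k}).
\end{equation}

Call $F$ {\bf good} if it is tame and $m(F)\ge n^{-2000}$. A ball of radius $2$ meets $\lesssim1$ nodal components of a good function. By \eqref{anti}, $u+tX$ is good outside an event of probability $n^{-1900}$ whenever $u$ is tame.

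\medskip\noindent
{\bf Convention.} The events on which one of our fields fails to be tame, or good, are called \emph{exceptional}. By H\"older's inequality and \eqref{moments}, they contribute $O(n^{-200})$ to the expectations below. Additive errors $O(n^{-50})$ will never matter, and we omit them. In a bound for a directional derivative, such errors are understood for a direction of unit norm.

\begin{lemma}\label{lem:two}
Let $n^{-10}\le\delta\le\eta\le1$ and $2\delta\le\rho\le1$. For all $i,j\in I$,
\[
\Prob\big(\exists x\in\Sigma_\delta(B)\cap Q_i,\ \exists y\in\Sigma_\eta(B)\cap Q_j:\ \dist(x,y)\ge\rho\big)\lesssim\delta\eta\rho^{-2}.
\]
\end{lemma}

\begin{proof}
Take a $\delta$-net of $Q_i$ with $O(\delta^{-d})$ points. If $B$ is tame and the event occurs, some net point $x'$ satisfies $|B_{x'}|+|\nabla B_{x'}|\lesssim\delta$ and $\dist(x',y)\ge\rho/2$. For fixed $x'$, the first property has probability $\lesssim\delta^{d+1}$ by (H2).

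Cover $Q_j\setminus\ball(x',\rho/2)$ by $O(\log n)$ balls $\ball(z,c\varrho)$, where $\varrho=\min(1,\dist(z,x'))\ge\rho/2$. Fix one of them. Let $g$ be the conditional covariance of $B$ with $B_z$ given $(B_{x'},\nabla B_{x'})$, normalized so that $|g|=1$. Then $g$ and $\nabla g$ vanish at $x'$, the derivatives of $g$ are bounded, and $g(z)\ge\sqrt a\varrho^2$ by (H2). For small $c$, it follows that on the ball $g$ is of order $\varrho^2$ and $\varrho^p|\nabla^pg|=O(\varrho^2)$ for $p\le k$.

Write $B=B^\perp+Ng$. The field $B^\perp$ is independent of $N$ and determines $(B_{x'},\nabla B_{x'})$. Put $u=B^\perp/g$, so that $\varrho^k|\nabla^ku|\lesssim\varrho^{-2}$. A point of $\Sigma_\eta(B)$ in the ball satisfies $|u+N|+\varrho|\nabla u|\lesssim\eta\varrho^{-2}$. By Lemma \ref{lem:yomdin}(a), the conditional probability given $B^\perp$ that there is such a point is $\lesssim\eta\rho^{-2}$. Summing over the balls and the net proves the lemma.
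\end{proof}

\subsection{Elements of Malliavin calculus}
We refer to \cite{NP} for background. Let $\mathrm D$ be the Malliavin derivative with respect to $B$, and $\mathrm D^*$ its adjoint. With $B'$ an independent copy of $B$, let
\[
P_sG(B)=\E'G\big(e^{-s}B+\sqrt{1-e^{-2s}}B'\big)
\]
be the Ornstein--Uhlenbeck semigroup. It is self-adjoint, $\mathrm DP_s=e^{-s}P_s\mathrm D$, and
\begin{equation}\label{varformula}
\Var G=2\int_0^\infty\E|\mathrm DP_sG|^2ds .
\end{equation}
For $G\in\mathbb D^{1,2}$ and $W\in\mathbb D^{1,2}(\HH)$, duality and the standard bound on $\E(\mathrm D^*W)^2$ give
\begin{equation}\label{duality}
\big(\E\langle\mathrm DG,W\rangle\big)^2\le\Var G\cdot\big(\E|W|^2+\E\norm{\mathrm DW}_{HS}^2\big).
\end{equation}

We will use the second order Poincar\'e inequality in the following form.

\begin{theorem}[Chatterjee \cite{Chatterjee}; Nourdin, Peccati, Reinert \cite{NPR}]\label{thm:poincare}
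If $G\in\mathbb D^{2,4}$ has positive variance, then
\[
d_W\left(\frac{G-\E G}{\sqrt{\Var G}},N\right)\le\frac{\sqrt{10}}{2\Var G}\big(\E\norm{\mathrm D^2G}_{op}^4\big)^{1/4}\big(\E|\mathrm DG|^4\big)^{1/4}.
\]
\end{theorem}

\subsection{The smoothed functional}
For $n^{-5}\le\delta\le1$, define
\[
\Phi_\delta(u)=\E\,Y(u+\delta\xi).
\]
Adding $v=\sum_i\chi_iv_i$ to $u$ amounts to shifting each $\xi_i$ by $v_i/\delta$. By the Cameron--Martin theorem and \eqref{moments}, $\Phi_\delta$ is smooth in all such directions, and
\begin{equation}\label{crude}
|\partial_v^p\Phi_\delta(u)|\lesssim n(1+\norm u_{C^k})\,\delta^{-p}\Big(\sum_i\norm{v_i}_i^2\Big)^{p/2},\qquad p=1,2,3.
\end{equation}
This applies to every $h=\sum_i\chi_ih\in\HH$. So $\Phi_\delta(B)\in\mathbb D^{2,4}$, and its Malliavin derivatives are its directional derivatives.

Outside exceptional events, $Y(B)=Y(B+\delta\xi)$ unless $\Sigma_\delta(B)\neq\emptyset$, which has probability $\lesssim n\delta$. By \eqref{moments},
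\begin{equation}\label{tiny}
\norm{Y-\Phi_\delta(B)}_{L^2}\le1\qquad\text{for }\delta\le2n^{-5}.
\end{equation}

\begin{lemma}\label{lem:cell}
Let $u$ be tame and $v\in H^\ell(Q_i^*)$. Then
\[
|\partial_{\chi_iv}\Phi_\delta(u)|\lesssim\delta^{-1}\norm v_i\,\one_{i\in U_\delta(u)} .
\]
Suppose in addition that $\Sigma_\delta(u)\cap Q_i\subset\ball(y,\rho)\subset Q_i^*$, where $\rho\ge\delta$ and $v(y)=0$. Then the right-hand side may be multiplied by $\rho$.
\end{lemma}

\begin{proof}
Assume $\norm v_i=1$, and put $\vartheta=n^{-70}$ and $F=u+\delta\xi$. By \eqref{crude}, the derivative equals
\[
\vartheta^{-1}\E\big[Y(F+\vartheta\chi_iv)-Y(F)\big]
\]
up to a negligible error. The two functions agree outside $Q_i$, so the difference is $\lesssim1$ when both are good. It vanishes unless $F+t\chi_iv$ has a singular zero $x\in Q_i$ for some $t\in[0,\vartheta]$.

Such an $x$ belongs to $\Sigma_\delta(u)$ and satisfies $|F(x)|+|\nabla F(x)|\lesssim\vartheta$. By \eqref{anti}, this has probability $\lesssim\vartheta/\delta$. Under the additional assumption we have $x\in\ball(y,\rho)$ and $|v(x)|=O(\rho)$, so that $|F(x)|+\rho|\nabla F(x)|\lesssim\vartheta\rho$. The probability is then $\lesssim\vartheta\rho/\delta$.
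\end{proof}

Let $G=\Phi_\delta(B)$. Lemma \ref{lem:cell}, the Cauchy--Schwarz inequality and \eqref{bessel} give
\begin{equation}\label{gradient}
|\mathrm DP_sG|^2\lesssim e^{-2s}\Lambda\delta^{-2}\sum_i\big(P_s\one_{i\in U_\delta(B)}\big)^2,\qquad s\ge0.
\end{equation}
By \eqref{anti}, the variable $P_s\one_{i\in U_\delta(B)}$ has mean $\lesssim\delta$, and is itself $\lesssim\delta(s\wedge1)^{-1/2}$ when $B$ is tame. Hence
\begin{equation}\label{energy}
\E|\mathrm DP_sG|^2\lesssim\Lambda n\,e^{-2s}(s\wedge1)^{-1/2}.
\end{equation}
With \eqref{varformula} and \eqref{tiny}, this proves the upper bound
\begin{equation}\label{upper}
\Var Y\lesssim\Lambda n .
\end{equation}

\section{The Hessian of the smoothed functional}\label{sec:hess}

Let $X=(X_i)_{i\in I}$ be a centered, jointly Gaussian family, where $X_i$ is a $C^k$ field on $Q_i^*$. The $X_i$ need not be independent. Let $v=(v_i)$ belong to the Cameron--Martin space of $X$. For $S\subset I$, let $q(S)$ be the squared Cameron--Martin norm of $(v_i)_{i\in S}$ for the law of $X_S=(X_i)_{i\in S}$. Note that $q(S)\le q(I)$.

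\begin{lemma}\label{lem:akn}
For each $S\subset I$, let $T_S$ be a measurable function of $X_S$. Assume that $\sum_S|T_S|\le n^p$ everywhere, for a constant $p$. Then $f(t)=\E\sum_ST_S(X+tv)$ satisfies, for $j=1,2$,
\[
|f^{(j)}(0)|\le O_p(\log^2n)\,\E\sum_S|T_S|\,q(S)^{j/2}+n^{-200}q(I)^{j/2}.
\]
\end{lemma}

\begin{proof}
By scaling we may assume $q(I)=1$. The Cameron--Martin density of $X_S+tv_S$ is $\exp(tJ_S-t^2q(S)/2)$, where $J_S\sim N(0,q(S))$. Thus
\[
f'(0)=\E\sum_ST_SJ_S,\qquad f''(0)=\E\sum_ST_S\big(J_S^2-q(S)\big).
\]
Moreover, for every real $t$,
\begin{equation}\label{tilt}
\E\sum_S|T_S|\,e^{tJ_S-t^2q(S)/2}=\E\sum_S|T_S(X+tv)|\le n^p .
\end{equation}

Let $\omega(S)$ be the smallest integer power of $2$ that is at least $\max(\sqrt{q(S)},n^{-p-300})$. It takes $O(\log n)$ values. For each value $\omega$, apply \eqref{tilt} with $t=\pm1/\omega$ and keep only the sets with $\omega(S)=\omega$. This gives
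\[
\E\sum_S|T_S|\,e^{|J_S|/\omega(S)}=O(n^p\log n).
\]
Hence the terms with $|J_S|>(2p+600)\,\omega(S)\log n$ contribute $O(n^{-250})$ to both derivatives. The remaining terms obey the stated bound.
\end{proof}

We now explain how a sum over nodal components is put in this form. Let $u$ be tame and let $U\subset I$. For $S\subset U$ put
\[
F^S=u+\sum_{i\in S}\chi_iX_i .
\]
Call $\Gamma$ {\bf admissible with label $S$} if
\begin{itemize}
\item $\Gamma$ is a nodal component of $F^S$, and $S=\{i\in U:\dist(\Gamma,Q_i)\le1\}$;
\item $\norm{X_i}_{C^k}\le L$ for $i\in S$, and $|\nabla F^S|\ge n^{-2000}$ on $\Gamma$.
\end{itemize}
In that case $F^{S'}=F^S$ within distance $1$ of $\Gamma$ whenever $S\subset S'\subset U$. Admissible components have three properties.
\begin{itemize}
\item[(A1)] Those with label $S$, and the restriction of $F^U$ to their $1$-neighborhoods, are determined by $X_S$.
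\item[(A2)] Their total number is always at most $n^p$, with $p$ depending only on $d$. Indeed, two distinct ones, with labels $S$ and $S'$, are nodal components of the tame function $F^{S\cup S'}$. By the gradient bound they are at distance at least $n^{-2001}$ from each other.
\item[(A3)] If $F^U$ is good and $\norm{X_i}_{C^k}\le L$ for all $i$, they are exactly the nodal components of $F^U$. Each $i\in U$ then belongs to the label of $\lesssim1$ of them.
\end{itemize}

\begin{proposition}\label{prop:smooth}
Let $G=\Phi_\delta(B)$, and suppose $\Var G>0$. Then
\[
d_W\left(\frac{G-\E G}{\sqrt{\Var G}},N\right)\lesssim\frac{\Lambda^{3/2}n^{1/2}}{\delta^3\Var G}.
\]
\end{proposition}

\begin{proof}
Fix a tame $u$ and $h\in\HH$. Take $U=I$, $X_i=\delta\xi_i$ and $v_i=h|_{Q_i^*}$, so that $q(S)=\delta^{-2}\sum_{i\in S}\norm h_i^2$. Let $T_S$ be the sum of $\varphi$ over the admissible components with label $S$.

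By (A3), $\sum_ST_S=Y(u+\delta\xi)$ outside an exceptional event. Derivatives of expectations are obtained by integrating against the Cameron--Martin weights $J_I$ and $J_I^2-q(I)$, so this event affects them negligibly. Lemma \ref{lem:akn}, (A3) and \eqref{bessel} give
\[
|\partial_h^2\Phi_\delta(u)|\lesssim\delta^{-2}\sum_i\norm h_i^2\ \E\sum_{S\ni i}|T_S|\lesssim\delta^{-2}\Lambda|h|^2 .
\]
Thus $\norm{\mathrm D^2G}_{op}\lesssim\Lambda\delta^{-2}$ when $B$ is tame. Also $|\mathrm DG|^2\lesssim\Lambda n\delta^{-2}$, by \eqref{gradient} with $s=0$. Now apply Theorem \ref{thm:poincare}.
\end{proof}

\section{Removing the auxiliary noise}\label{sec:remove}

\begin{proposition}\label{prop:remove}
If $n^{-5}\le\delta\le n^{-1/10}$, then
\[
\Var\big(Y-\Phi_\delta(B)\big)\lesssim\Lambda n(\Lambda\delta)^{1/7}.
\]
\end{proposition}

Put $\Theta=\Phi_\delta-\Phi_{\sqrt2\delta}$ and
\[
\tau=(\Lambda\delta)^{1/7},\qquad\eta=\delta/\tau=\tau^6/\Lambda,\qquad\rho=\eta^{1/4}.
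\]
By \eqref{spectral}, these three numbers are at most a fixed negative power of $n$. It suffices to prove
\begin{equation}\label{onestep}
\Var\Theta(B)\lesssim\Lambda n\tau .
\end{equation}
Indeed, we may then add up the standard deviations along the sequence $2^{-j/2}\delta$ until \eqref{tiny} applies.

We first study $\Theta$ after a further smoothing by an independent copy $B'$ of the field itself. Let
\[
\Psi(u)=\E\,\Theta(u+\eta B').
\]

\begin{lemma}\label{lem:key}
There is a nonnegative function $b(u)$ such that, for every tame $u$ and $h\in\HH$,
\[
|\partial_h\Psi(u)|^2\lesssim\eta^{-2}\,b(u)\sum_{i\in U_\eta(u)}\norm h_i^2,
\]
and such that $\E\,b(\alpha B)\lesssim\tau\eta n$ for all $\alpha\in[1/2,1]$.
\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma_\eta(u)$ and $U=U_\eta(u)$.

\medskip
{\it Step 1: isolated points.}
Call $y\in\Sigma$ \emph{isolated} if
\begin{equation}\label{isolated}
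\Sigma\cap\ball(y,1)\subset\ball(y,\rho)\qquad\text{and}\qquad\sum_{j\in U:\ \dist(x_j,y)>1/2}\norm{C_y}_j^2\le\tau^5 .
\end{equation}
Let $U'$ be the set of $i$ such that $Q_i$ contains a non-isolated point of $\Sigma$, and put
\[
b(u)=\tau|U|+|U'| .
\]

Suppose that $u=\alpha B$. Then $\E|U|\lesssim\eta n$. By Lemma \ref{lem:two}, the first condition in \eqref{isolated} fails at some point of $\Sigma\cap Q_i$ with probability $\lesssim\eta^2\rho^{-2}\le\tau\eta$. By Markov's inequality, Lemma \ref{lem:two} and \eqref{rows}, the second fails with probability
\[
\lesssim\tau^{-5}\eta^2\sum_jc_{ji}^2\lesssim\tau^{-5}\eta^2\Lambda=\tau\eta .
\]
This proves the bound on $\E\,b(\alpha B)$.

Now fix a tame $u$. Let $\mathcal P$ be a maximal set of isolated points at mutual distances at least $1$. Say that $i\in U$ is \emph{attached} to $y\in\mathcal P$ if $\dist(x_i,y)\le1/2$. In that case \eqref{isolated} gives
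\[
\Sigma\cap Q_i\subset\ball(y,\rho)\subset Q_i^*,
\]
so $i$ is attached to only one point. By maximality of $\mathcal P$, every $i\in U\setminus U'$ is attached to some point.

Put $a_y=h(y)/C(y,y)$. Let $v_i=a_yC_y$ if $i$ is attached to $y$, and $v_i=0$ for all other $i\in I$. For attached $i$ we have $|a_y|+\norm{v_i}_i=O(\norm h_i)$ and $(h-v_i)(y)=0$. We split $h$ as
\[
h=\sum_i\chi_i(h-v_i)+v,\qquad v=\sum_i\chi_iv_i .
\]

\medskip
{\it Step 2: the direction $h-v$.}
When $B'$ is tame, $\Sigma_{\sqrt2\delta}(u+\eta B')\subset\Sigma$. For $i\in U$, this set meets $Q_i$ with probability $\lesssim\delta/\eta$, by \eqref{anti}. Apply Lemma \ref{lem:cell} to $\Phi_\delta$ and $\Phi_{\sqrt2\delta}$ at $u+\eta B'$, using its second part for the attached cells. We obtain
\[
|\partial_{h-v}\Psi(u)|\lesssim\eta^{-1}\Big(\rho\sum_{i\in U}\norm h_i+\sum_{i\in U'}\norm h_i\Big).
\]
Since $\rho^2\le\tau$, the Cauchy--Schwarz inequality gives the required bound for this direction.

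\medskip
{\it Step 3: the cost of shifting by $v$.}
Let $X_i=\eta B'+\delta\xi_i$ on $Q_i^*$, and define $q(S)$ from $X$ and $(v_i)$ as in Section \ref{sec:hess}. For any $g\in\HH$, the shift of $X_S$ can be produced by adding $g/\eta$ to $B'$ and $(v_i-g)/\delta$ to $\xi_i$. Hence
\begin{equation}\label{cost}
q(S)\le\eta^{-2}|g|^2+\delta^{-2}\sum_{i\in S}\norm{v_i-g}_i^2 .
\end{equation}
We claim that, for $S\subset U$,
\begin{equation}\label{qbound}
q(S)\lesssim\eta^{-2}\,\mu(S)\sum_{i\in S}\norm h_i^2,\qquad
\mu(S)=\begin{cases}1&\text{if }|S|\le\tau^{-3},\\ \tau^{-2}&\text{otherwise.}\end{cases}
\end{equation}
The second case follows by taking $g=0$.

In the first case, let $\mathcal P_S$ be the set of points to which some $i\in S$ is attached. Put
\[
g=\sum_{y\in\mathcal P_S}a_yC_y,\qquad \mathfrak a^2=\sum_{y\in\mathcal P_S}a_y^2\lesssim\sum_{i\in S}\norm h_i^2 .
\]
For $i\in S$, the function $g-v_i$ is the sum of $a_yC_y$ over those $y\in\mathcal P_S$ with $\dist(x_i,y)>1/2$. Minkowski's inequality and \eqref{isolated} give
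\[
\Big(\sum_{i\in S}\norm{v_i-g}_i^2\Big)^{1/2}\le\tau^{5/2}\sum_{y\in\mathcal P_S}|a_y|\le\tau\mathfrak a .
\]
Each $y\in\mathcal P_S$ has its own attached index $i\in S$, and $|g(y)|=O(|a_y|+\norm{g-v_i}_i)$. Therefore $|g|^2=\sum_ya_yg(y)=O(\mathfrak a^2)$. Since $\tau/\delta=1/\eta$, inequality \eqref{cost} yields \eqref{qbound}.

\medskip
{\it Step 4: most components cancel.}
Let $\xi'$ be an independent copy of $\xi$. We condition on it and assume that it is tame. With $F=u+\sum_{i\in I}\chi_iX_i=u+\eta B'+\delta\xi$, the quantity $\Psi(u)$ is the expectation of $Y(F)-Y(F+\delta\xi')$. We work outside the exceptional events.

On a cell $Q_i$ with $i\notin U$ we have $|u|+|\nabla u|>L^2\eta$, whereas all our perturbations are $O(L\eta)$ in $C^1$. So the terms $\chi_iX_i$ with $i\notin U$ can be switched off continuously without creating a singular zero. Put $F_1=F^U$ and $F_2=F^U+\delta\xi'$. Then $F_1$ and $F_2$ are good, $\Sigma_\delta(F_1)\subset\Sigma_\delta(F)$, and
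\[
Y(F)-Y(F+\delta\xi')=Y(F_1)-Y(F_2).
\]

Let $e=O(L\delta)$ be a bound for $\norm{F_1-F_2}_{C^1}$. Outside $\Sigma_\delta(F_1)$, the inequality $|F_1|\le2e$ implies $|\nabla F_1|\ge L^2\delta/2$. Consider a zero of $F_1$ or of $F_2$ at distance at least $1/4$ from $\Sigma_\delta(F_1)$. It lies on a gradient line of $F_1$ that runs from level $-2e$ to level $2e$ and has length $O(1/L)$. Along this segment both functions have positive derivative and vanish exactly once. Consequently, a nodal component of either function at distance at least $1/4$ from $\Sigma_\delta(F_1)$ is carried diffeomorphically, by these segments, onto a nodal component of the other.

Call two such components \emph{paired} if both are at distance at least $1/4$ from $\Sigma_\delta(F_1)$. Paired components cancel in $Y(F_1)-Y(F_2)$. An unpaired component comes within distance $1/2$ of $\Sigma_\delta(F)$. Whether a component is paired depends only on $F_1$ and $F_2$ in its $1$-neighborhood.

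Use the construction of Section \ref{sec:hess} twice, with the tame functions $u$ and $u+\delta\xi'$. For $S\subset U$, let $T_S$ be the sum of $\varphi$ over the unpaired admissible components with label $S$ for the first function, minus the corresponding sum for the second. By (A1) and (A2), the assumptions of Lemma \ref{lem:akn} hold. By (A3), outside the exceptional events,
\[
Y(F)-Y(F+\delta\xi')=\sum_ST_S,\qquad\sum_S|T_S|\lesssim|U_\delta(F)|,\qquad\sum_{S\ni i}|T_S|\lesssim1 .
\]

\medskip
{\it Step 5: the direction $v$.}
We have $U_\delta(F)\subset U$, so \eqref{anti} gives $\E|U_\delta(F)|\lesssim\tau|U|$. Summing the last inequality of Step 4 over $i\in U$ gives $\sum_{|S|>\tau^{-3}}|T_S|\lesssim\tau^3|U|$. Hence
\[
\E\sum_S|T_S|\,\mu(S)\lesssim\tau|U| .
\]
By Lemma \ref{lem:akn}, \eqref{qbound} and the Cauchy--Schwarz inequality,
\begin{align*}
|\partial_v\Psi(u)|^2&\lesssim\eta^{-2}\Big(\E\sum_S|T_S|\,\mu(S)\Big)\Big(\E\sum_S|T_S|\sum_{i\in S}\norm h_i^2\Big)\\
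&\lesssim\eta^{-2}\,\tau|U|\sum_{i\in U}\norm h_i^2 .
\end{align*}
Together with Step 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:remove}]
We prove \eqref{onestep}. Put $G=\Theta(B)$ and $\mathcal E(s)=\E|\mathrm DP_sG|^2$. Define $t$ by $1-e^{-2t}=\eta^2$, so that $P_tG=\Psi(e^{-t}B)$. Let $U=U_\eta(e^{-t}B)$.

For $2t\le s\le1$, consider the random direction
\[
h=\mathrm DP_{2s-t}G=e^{-(s-t)}P_{s-t}\mathrm DP_sG .
\]
By self-adjointness, $\mathcal E(s)=\E\langle\mathrm DP_tG,h\rangle$. Jensen's inequality, self-adjointness and \eqref{anti} give
\[
\E\big[\one_{i\in U}\norm h_i^2\big]\le\E\big[(P_{s-t}\one_{i\in U})\norm{\mathrm DP_sG}_i^2\big]\lesssim\eta s^{-1/2}\,\E\norm{\mathrm DP_sG}_i^2 .
\]
Sum over $i$ using \eqref{bessel}. Lemma \ref{lem:key} holds for each realization of $B$ and every direction, so
\[
\mathcal E(s)\lesssim\eta^{-1}(\tau\eta n)^{1/2}\big(\eta s^{-1/2}\Lambda\,\mathcal E(s)\big)^{1/2}.
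\]
That is, $\mathcal E(s)\lesssim\Lambda n\tau s^{-1/2}$.

For $s\ge1$ we have $\mathcal E(s)\le e^{-2(s-1)}\mathcal E(1)$. Finally, \eqref{energy} gives $\int_0^{2t}\mathcal E(s)ds\lesssim\Lambda n\eta\le\Lambda n\tau$. Inserting these three bounds in \eqref{varformula} proves \eqref{onestep}.
\end{proof}

\section{The variance lower bound and the proof of Theorem \ref{thm:main}}\label{sec:lower}

\begin{proposition}\label{prop:lower}
Let $0<\gamma<1/10$. If $\eps$ is small enough in terms of $\gamma$ and $d$, then $\Var Y\ge n^{1-\gamma}\Lambda^{-6}$ for large $n$.
\end{proposition}

\begin{proof}
In this proof we set
\[
\delta=n^{-5},\qquad G=\Phi_\delta(B),\qquad\eta=\Lambda^{-5}n^{-\gamma/2},\qquad\zeta=\eta^{3/5}.
\]
We apply \eqref{duality} with a vector field that pushes $B$ through the transitions provided by (H3).

\medskip
{\it Step 1: the vector field.}
Choose triples $(D_j,z_j,u_j)$ as in (H3), with the sets $D_j$ at mutual distances at least $1$. Their number can be taken of order $n$.

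The Hessian of $u_j$ at $z_j$ has inverse bounded by $1/a$, and $\norm{u_j}_{C^3}=O(1)$. We may assume that $r$ was chosen small in terms of these bounds. By the implicit function theorem and isotopy invariance, there is a constant $b_0>0$ such that every $F$ with $\norm{F-u_j}_{C^2(D_j)}\le2b_0$ has the following properties.
\begin{itemize}
\item It has no zero on $\partial D_j$. It has exactly one critical point $z_j(F)$ in $\ball(z_j,r)$, and this is its only possible singular zero in $D_j$.
\item The critical value $\nu_j(F)=F(z_j(F))$ satisfies $\partial_v\nu_j(F)=v(z_j(F))$.
\item If $\nu_j(F)\ne0$, then $Y_{D_j}(F)=y_j+\kappa_j\one_{\nu_j(F)>0}$, where $y_j$ and $\kappa_j$ do not depend on $F$ and $|\kappa_j|\ge a$.
\end{itemize}

Let $\omega:\R_+\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $g_j=C_{z_j}$ and
\[
\psi_j=\operatorname{sgn}(\kappa_j)\ \omega\Big(\frac{\norm{B-u_j}_{C^2(D_j)}}{b_0}\Big)\,\omega\Big(\frac{|\nu_j(B)|}\eta\Big),\qquad W=\sum_j\psi_jg_j .
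\]
As a function of $B\in C^2(D_j)$, the weight $\psi_j$ is $O(1/\eta)$-Lipschitz. It vanishes unless $\Sigma_\eta(B)$ meets $\ball(z_j,r)$, which has probability $\lesssim\eta$. By duality from \eqref{bessel}, $|\sum_jt_jg_j|^2\lesssim\Lambda\sum_jt_j^2$ for all real $t_j$. Hence
\begin{equation}\label{Wnorm}
\E|W|^2\lesssim\Lambda\eta n,\qquad\E\norm{\mathrm DW}_{HS}^2\lesssim\Lambda\sum_j\E|\mathrm D\psi_j|^2\lesssim\Lambda n/\eta .
\end{equation}

Let $I_j$ be the set of $i$ such that $Q_i$ meets $\ball(z_j,2r)$. The function $\theta_j=\sum_{i\in I_j}\chi_i$ equals $1$ on that ball and is supported in $D_j$. We split $W$ as
\begin{equation}\label{Wsplit}
W=\sum_j\psi_j\theta_jg_j+\sum_i\chi_iW_i,\qquad W_i=\sum_{j:\ i\notin I_j}\psi_jg_j .
\end{equation}

\medskip
{\it Step 2: the first sum.}
Let $F=B+\delta\xi$ and $\vartheta=n^{-70}$, and suppose that $\psi_j\ne0$. Adding $\vartheta\theta_jg_j$ to $F$ affects only the components contained in $D_j$, and it increases $\nu_j$ by at least $a\vartheta/2$. Using a difference quotient as in Lemma \ref{lem:cell}, we get
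\[
\E\big[\psi_j\,\partial_{\theta_jg_j}\Phi_\delta(B)\big]\ge a\vartheta^{-1}\,\Prob\big(|\psi_j|=1,\ -a\vartheta/2<\nu_j(F)<0\big).
\]

We check that this probability is at least $c\vartheta$. With $g=g_j/|g_j|$, decompose orthogonally $B=B^\perp+Ng$ and $u_j=u^\perp+\alpha g$, where $|\alpha|\le A$. Choose constants $0<b_2\ll b_1\ll b_0$. The event $\norm{B^\perp-u^\perp}_{C^2(D_j)}\le b_2$ has probability at least $c$. Indeed, by (H1) and compactness, $O(1)$ balls of radius $b_2$ in $C^2(D_j)$ carry half of the law of $B^\perp$. By Anderson's inequality, the centered ball therefore has probability at least $c$. By the Cameron--Martin theorem, translating it by $u^\perp$ costs at most a factor $e^{-A^2/2}$.

On this event, and for tame $\xi$, let $N$ run through $[\alpha-b_1,\alpha+b_1]$. Then $B$ stays within $b_0/2$ of $u_j$, while $\nu_j(F)$ moves at bounded speed from below $-c$ to above $c$. So it lies in $(-a\vartheta/2,0)$ for a set of values of $N$ of measure at least $c\vartheta$. For these values $|\nu_j(B)|\lesssim\delta$, and hence $|\psi_j|=1$.

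Thus the first sum in \eqref{Wsplit} contributes at least $cn$ to $\E\langle\mathrm DG,W\rangle$.

\medskip
{\it Step 3: the second sum.}
Put $Z_i(B)=\norm{W_i}_i$. By Lemma \ref{lem:cell}, the contribution of the second sum is, in absolute value,
\begin{equation}\label{off}
\lesssim\delta^{-1}\sum_i\E\big[\one_{i\in U_\delta(B)}Z_i(B)\big].
\end{equation}
By \eqref{bessel} and \eqref{Wnorm}, $\sum_i\E Z_i^2\lesssim\Lambda^2\eta n$. So $Z_i$ is small on average, and we must show that it remains small on the rare event $i\in U_\delta(B)$.

Let $g=C_{x_i}$ and $s\in[0,\zeta]$. If $\psi_j$ is nonzero at $B$ or at $B+sg$, then $\Sigma_\zeta(B)$ meets $\ball(z_j,r)$. Call the latter event $E_j$. We have
\[
|Z_i(B+sg)-Z_i(B)|\lesssim\frac\zeta\eta\sum_{j:\ i\notin I_j}\norm g_{C^2(D_j)}\norm{g_j}_i\,\one_{E_j}.
\]
For $i\notin I_j$, the sets $Q_i$ and $\ball(z_j,r)$ are at distance at least $r$. Lemma \ref{lem:two} then gives $\Prob(i\in U_\delta(B),\,E_j)\lesssim\delta\zeta$. Also $\sum_j\norm g_{C^2(D_j)}\norm{g_j}_i\lesssim\Lambda$, by the Cauchy--Schwarz inequality and \eqref{rows}. Therefore
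\begin{equation}\label{off1}
\E\big[\one_{i\in U_\delta(B)}|Z_i(B+sg)-Z_i(B)|\big]\lesssim\delta\Lambda\zeta^2/\eta=\delta\Lambda\eta^{1/5}.
\end{equation}

Next we average over $s$. The Cameron--Martin density of $B+sg$ is at most $e^{sB_{x_i}}$, which is $O(1)$ for tame $B$. By \eqref{sard}, the set of $s\in[0,\zeta]$ with $i\in U_\delta(B-sg)$ has measure $\lesssim\delta$. It is empty unless $i\in U_\zeta(B)$. Hence
\begin{equation}\label{off2}
\begin{split}
\frac1\zeta\int_0^\zeta\E\big[\one_{i\in U_\delta(B)}Z_i(B+sg)\big]ds&\lesssim\frac\delta\zeta\,\E\big[\one_{i\in U_\zeta(B)}Z_i(B)\big]\\
&\lesssim\delta\zeta^{-1/2}(\E Z_i^2)^{1/2}.
\end{split}
\end{equation}
By \eqref{off1} and \eqref{off2}, the quantity \eqref{off} is
\[
\lesssim n\Lambda\eta^{1/5}+n\Lambda(\eta/\zeta)^{1/2}=2n^{1-\gamma/10}.
\]

\medskip
{\it Step 4: conclusion.}
For small $\eps$, Steps 2 and 3 give $\E\langle\mathrm DG,W\rangle\ge cn$. By \eqref{duality} and \eqref{Wnorm}, $\Var G\gtrsim n\eta/\Lambda=n^{1-\gamma/2}\Lambda^{-6}$. The proposition now follows from \eqref{tiny}.
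\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\gamma$ is small, and we take $\eps$ much smaller than $\gamma$. The variance bounds are \eqref{upper} and Proposition \ref{prop:lower}.

Let $\delta=n^{-3/20}$ and $G=\Phi_\delta(B)$. By Propositions \ref{prop:remove} and \ref{prop:lower}, and by \eqref{spectral},
\[
\left(\frac{\Var(Y-G)}{\Var Y}\right)^{1/2}\lesssim n^{\gamma/2}(\Lambda^{50}\delta)^{1/14}\le n^{\gamma/2-1/560}.
\]
The $L^2$ distance between the standardized versions of $Y$ and $G$ is at most twice the left-hand side. Also $\Var G\ge\frac12\Var Y$ for large $n$. So Proposition \ref{prop:smooth} gives
\[
d_W\left(\frac{G-\E G}{\sqrt{\Var G}},N\right)\lesssim n^{\gamma-1/2}\Lambda^{15/2}\delta^{-3}\le n^{\gamma-1/32}.
\]
For small $\gamma$ and $\eps$ and large $n$, the two errors add up to less than $n^{-1/600}$.
\end{proof}

\section{An application of Theorem \ref{thm:main}: Riemannian random waves}\label{sec:waves}

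\begin{proof}[Proof of Theorem \ref{thm:waves}]
Let $M=(X,\lambda^2g)$, so that $n=\lambda^d\Vol(X)$. Let $m$ be the number of frequencies in $(\lambda-w,\lambda]$, and put $B=(\Vol(X)/m)^{1/2}f_{\lambda,w}$.

We use H\"ormander's local Weyl law \cite{Hormander}, in the form recalled in \cite{CH}. Uniformly in $x,y\in X$ and $\mu\ge0$,
\[
\sum_{\lambda_j\le\mu}e_j(x)e_j(y)=(2\pi)^{-d}\int_{|\theta|\le\mu}e^{i\theta_1\dist_X(x,y)}d\theta+O(1+\mu^{d-1}).
\]
For large $w_0$, it follows that $m$ is of order $w\lambda^{d-1}$ and that
\begin{equation}\label{weyl}
C(x,y)=k_{w/\lambda}(\dist_M(x,y))+O(1/w).
\end{equation}
Here $k_\beta$ is the radial Fourier transform of the uniform probability measure on $\{1-\beta\le|\theta|\le1\}$, or on $S^{d-1}$ if $\beta=0$. It tends to $0$ at infinity, uniformly in $\beta$.

\medskip
{\it Step 1: the spectral condition and \textup{(H1)}.}
The covariance operator is $n/m$ times an orthogonal projection. So $\Lambda$ is of order $\lambda/w$, and \eqref{spectral} holds in the stated range if $w_0$ is large.

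The geometry of $M$ is bounded uniformly in $\lambda\ge1$. All frequencies of $B$ on $M$ are at most $1$, so $\E|\Delta^pB_x|^2\le\E B_x^2=O(1)$ for every $p$. Interior elliptic estimates give (H1).

To obtain (H2) and (H3) with uniform constants for $w\ge w_0$, it suffices to obtain them along a subsequence of any sequence of parameters and base points with $w\to\infty$. We may thus assume that $w/\lambda\to\beta\in[0,1]$. By \eqref{weyl} and (H1), the covariance in normal coordinates at the base point converges to $k_\beta(|x-y|)$, locally uniformly with all derivatives. The support of the limiting spectral measure contains $S^{d-1}$.

\medskip
{\it Step 2: assumption \textup{(H2)}.}
The functions $1,\theta_1,\ldots,\theta_d$ are linearly independent on $S^{d-1}$, which gives the first part. For the second, we may assume that $\varrho=\dist_M(x,y)$ has a limit in $[0,\infty]$.

If $\varrho\to\infty$, then $C(x,y)\to0$ by \eqref{weyl}, and $\nabla_xC(x,y)\to0$ by interpolation with (H1). The conditional variance tends to $1$.

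If the limit is positive and finite, the limiting conditional variance is positive, because $\theta\mapsto e^{i\langle y,\theta\rangle}$ is not affine on $S^{d-1}$ for $y\ne0$ and $d\ge2$.

If $\varrho\to0$, let $e$ be the unit direction from $x$ to $y$. Then
\[
B_y-B_x-\varrho\,\partial_eB_x=\tfrac12\varrho^2\partial_e^2B_x+O_{L^2}(\varrho^3).
\]
The claim follows because $\langle e,\theta\rangle^2$ is not affine on $S^{d-1}$.

\medskip
{\it Step 3: assumption \textup{(H3)}.}
Let $\mathcal V$ be the closure in $C^\infty(\R^d)$ of the real span of the translates of $k_\beta(|\cdot|)$. It suffices to find $u\in\mathcal V$ and a bounded open set $D$ such that:
\begin{itemize}
\item $u$ has no zero on $\partial D$;
\item $u$ has exactly one singular zero $z$ in $D$, and its Hessian there is invertible;
\item $Y_D(u+s)\ne Y_D(u-s)$ for small $s>0$.
\end{itemize}
Indeed, we can approximate such a $u$ in $C^3(\overline D)$ by a finite combination of translates. We then replace these by the corresponding functions $C_y$, and add a small multiple of $C_z$ to bring the critical value back to zero. The result has bounded norm in $\HH$, and the three properties persist with uniform bounds.

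A compactly supported distribution annihilates $\mathcal V$ only if its Fourier transform vanishes on the support of the spectral measure. By the Hahn--Banach theorem, $\mathcal V$ contains all real superpositions of plane waves with frequencies in $S^{d-1}$. If $\beta>0$, analyticity shows that $\mathcal V=C^\infty(\R^d)$.

\smallskip
\emph{The case $\varphi=1$.} The function $J=k_0$ solves $J''+\frac{d-1}\varrho J'+J=0$ with $J(0)=1$. Let $j$ be its first zero and $j'>j$ its first positive critical point. Then $J<0$ on $(j,j']$. Since $J^2+J'^2$ is strictly decreasing, $|J(\varrho)|<|J(j')|$ for $\varrho>j'$. With $p=(j,0,\ldots,0)$, put
\[
u(x)=J(|x-p|)+J(|x+p|),\qquad D=\ball(p,j')\cup\ball(-p,j').
\]
Then $u\in\mathcal V$. It is negative on $\partial D$, and also on $D\cap\{x_1=0\}$ except at the origin. The origin is a singular zero, with Hessian
\[
\frac{2|J'(j)|}j\,\mathrm{diag}(d-1,-1,\ldots,-1).
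\]

Any other singular zeros can be removed. By Step 2, the elements of $\mathcal V$ whose value and gradient vanish at $0$ have no other common zero. By Sard's theorem, adding a small generic combination of finitely many of them leaves $0$ as the only singular zero in $\overline D$. This preserves the sign properties above and the signature of the Hessian.

For small $s>0$, the zero set of $u-s$ has two sheets near the origin, one on each side of $\{x_1=0\}$. They belong to different components in $D$, because $u-s<0$ on $\partial D$ and on $D\cap\{x_1=0\}$. Passing to $u+s$ replaces these two components by their connected sum, and moves the others by an isotopy. The count therefore drops by one.

\smallskip
\emph{General $\varphi$, with $\beta>0$.} Let $\Gamma\subset\R^d$ satisfy $\varphi(\Gamma)\ne0$, and let $D$ be a ball containing it. Take a Morse function $u_0$ with distinct critical values, positive on $\partial D$, whose zero set in $D$ is regular and equal to $\Gamma$. As $t$ increases from $0$ to $\infty$, the quantity $Y_D(u_0+t)$ goes from $\varphi(\Gamma)$ to $0$. It thus jumps at some $t$, and $u=u_0+t$ has the three required properties.

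\medskip
{\it Step 4: conclusion.}
Theorem \ref{thm:main} now gives all the assertions about nodal components.

Finally, consider the graph whose vertices are the nodal domains and whose edges are the nodal components. It is connected, and its fundamental group is a quotient of $\pi_1(X)$. So the number of nodal domains and the number of nodal components differ by at most $1+b_1(X)$, where $b_1$ is the first Betti number. Since the variance is at least $n^{1/2}$, the assertions carry over to nodal domains.
\end{proof}

\end{document}
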